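# The Operator Norm Ball Minimizes Affine Shadows in Matrix Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Affine quermassintegrals measure a body in $\mathbb R^n$ by a negative moment of the volumes of its projections, and at fixed volume they are smallest for ellipsoids. We solve the corresponding isoperimetric problem for sets of $n\times m$ matrices whose columns are all projected onto the same $k$-dimensional subspace. For $m\ge2$, ellipsoids are not optimal. We prove that the unit ball of the operator norm is a minimizer among all Borel sets, for every $n$, $m$ and $k$ and at the best possible exponent. Up to translations and multiplication by invertible matrices on either side, it is the only convex minimizer. The result follows from a sharp reverse inequality for the Radon transform of functions of a matrix argument, in which powers of $\det(I-Z^\top Z)$ are extremal. The proof uses graph coordinates on the Grassmannian to reduce the problem to a planar inequality, which we establish by mass transport.

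## 1 Introduction

Lutwak (1984) defined the affine quermassintegrals of a convex body in $\mathbb R^n$ through the mean of order $-n$ of the volumes of its $k$-dimensional projections. Grinberg (1991) showed that they are invariant under volume-preserving affine maps. Milman and Yehudayoff (2023) proved Lutwak's conjecture that ellipsoids minimize them at fixed volume. Their theorem contains the symmetric Blaschke–Santaló inequality ($k=1$) and Petty's projection inequality ($k=n-1$).

This theory has been extended in three directions.

- **Nonconvex sets.** Gardner (2006, Problem 9.4) asked whether convexity is needed. Milman and Yehudayoff removed it for $k=1$. Karasev, Petrunin and Plakhov (2026) treated the ordinary mean of hyperplane shadows, and Abas (2026) obtained the affine inequality for $k=n-1$.
- **Functions.** Bennett and Tao (2023) proved reverse $L^p$ inequalities, with $p<1$, for tomographic transforms.
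- **Matrices.** Haddad et al. (2023a, 2023b) and Haddad (2023) proved affine inequalities for bodies of matrices built from convex bodies. One example is the set of linear maps that send one body into another.

We consider an arbitrary set $K$ of $n\times m$ matrices and project each of its columns onto the same subspace $F\subset\mathbb R^n$. The question is how small these shadows can be, on average over $F$, when the volume of $K$ is fixed. These projections underlie the Radon transform of functions of a matrix argument (Ournycheva and Rubin, 2004). For $n=2$, they describe the region occupied by a cloud of freely moving particles.

The theorem of Milman and Yehudayoff in $\mathbb R^{nm}$ does not answer this question. For $m\ge2$, our projections form a null subset of the Grassmannian of $km$-dimensional subspaces. The minimizers also change. For $n=m=2$ and $k=1$, the squared shadow area divided by the volume is $2$ for the Euclidean ball, but $3/2$ for the operator norm ball. Hence no symmetrization that converges to a Euclidean ball can give the answer. The closest earlier result is the volume bound of Haddad et al. (2023b) for balls of operators, which is related to the case $k=1$.

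We determine the sharp constant for all $n$, $m$ and $k$, and we classify the convex minimizers. The first step absorbs the normalizing factor of an orthonormal basis into the projected variable, which turns the Grassmannian average into a Lebesgue integral. We then integrate one matrix entry at a time, using a sharp planar inequality. Finally, we add one column at a time.

The last step changes the Lebesgue exponents, so even the result for convex bodies needs a family of inequalities for functions. We therefore include a full proof for $m=1$, which corresponds to the settings of Gardner and of Bennett and Tao. Our main contribution is the case $m\ge2$, which we have not found stated in the literature.

Sections 2 and 3 fix notation and recall the facts we use. Section 4 describes the reparameterization and the planar inequality. Section 5 states the main theorems, Section 6 gives two applications, and Section 7 discusses what remains open. The proofs of the theorems are in the Supplementary Material.

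## 2 Review of affine quermassintegrals

Throughout, $1\le k<n$ and $m\ge1$. Let $M_{n,m}$ be the space of real $n\times m$ matrices, and let $|\cdot|$ denote Lebesgue measure. Let $dF$ be the invariant probability measure on the Grassmannian $G_{n,k}$.

For $F\in G_{n,k}$, let the columns of $\Gamma\in M_{n,k}$ and $\Gamma_0\in M_{n,n-k}$ be orthonormal bases of $F$ and $F^\perp$. The *shadow* of $K\subset M_{n,m}$ is
$$P_FK=\{\Gamma^\top Z:Z\in K\}\subset M_{k,m}.$$
Its volume does not depend on the basis. If $K$ is Borel, this volume is a measurable function of $F$, because analytic sets are universally measurable.

For a convex body $K\subset\mathbb R^n$, Milman and Yehudayoff (2023) proved
$$\Big(\int_{G_{n,k}}|P_FK|^{-n}\,dF\Big)^{-1}\ge\frac{\omega_k^n}{\omega_n^k}\,|K|^k,\tag{1}$$
with equality if and only if $K$ is an ellipsoid. Here $\omega_j$ is the volume of the unit ball of $\mathbb R^j$. We use only the equality statement.

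We also use the reverse Minkowski inequality (Hardy, Littlewood and Pólya, 1952). For measurable $\chi\ge0$ and $r<1$ with $r\ne0$,
$$\Big\|\int\chi(\cdot,w)\,dw\Big\|_r\ge\int\|\chi(\cdot,w)\|_r\,dw.\tag{2}$$
Equality holds when $\chi$ is a product of functions of its two arguments. Our conventions are $0^{-1}=\infty$, $\infty^{-1}=0$ and $0\cdot\infty=0$.

## 3 Review of the Radon transform on matrix spaces

For a Borel function $f\ge0$ on $M_{n,m}$, put
$$R_Ff(X)=\int_{M_{n-k,m}}f(\Gamma X+\Gamma_0Y)\,dY,\qquad X\in M_{k,m}.$$
For $\beta,j>0$ and a function $g\ge0$ on a Euclidean space, write
$$[g]_{\beta,j}=\Big(\int g^{\beta/(\beta+j)}\Big)^{\beta+j}=\|g\|_{\beta/(\beta+j)}^{\beta}.$$

**The operator norm ball.** Let $\mathcal B_{n,m}=\{Z:ZZ^\top\preceq I_n\}$. Write $Z=(z,Z')$, where $z$ is the first column. For $|z|<1$,
$$(z,Z')\in\mathcal B_{n,m}\iff Z'=(I-zz^\top)^{1/2}W\ \text{ with }W\in\mathcal B_{n,m-1}.\tag{3}$$
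This substitution has Jacobian $(1-|z|^2)^{(m-1)/2}$, and it gives $\det(I-ZZ^\top)=(1-|z|^2)\det(I-WW^\top)$. Induction on $m$ yields the classical integral
$$D_{n,m}(s):=\int_{\mathcal B_{n,m}}\det(I-Z^\top Z)^{s/2}\,dZ=\prod_{j=0}^{m-1}\frac{\pi^{n/2}\,\Gamma(\frac{s+j}{2}+1)}{\Gamma(\frac{s+j+n}{2}+1)},\qquad s\ge0,$$
where $\Gamma(\cdot)$ is the gamma function. In particular, $D_{n,m}(s)=D_{k,m}(s)\,D_{n-k,m}(s+k)$. Define
$$\Lambda_m(\beta)=\frac{D_{k,m}(\beta)^n}{D_{n,m}(\beta)^k}.$$
The product formula shows that, for $m\ge2$,
$$\Lambda_m(\beta)=\Lambda_{m-1}(\beta)\,\Lambda_1(\beta+m-1).\tag{4}$$

**Determinantal functions.** Let $f_*(Z)=\det(I-Z^\top Z)^{(\beta+k)/2}$ on $\mathcal B_{n,m}$, and let $f_*=0$ elsewhere. The substitution $Y=W(I-X^\top X)^{1/2}$ gives
$$R_Ff_*(X)=D_{n-k,m}(\beta+k)\det(I-X^\top X)^{(\beta+n)/2}\,\mathbf 1_{\mathcal B_{k,m}}(X).$$
Consequently, for every $F$,
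$$[R_Ff_*]_{\beta,n}=\Lambda_m(\beta)\,[f_*]_{\beta,k}.\tag{5}$$

## 4 Reparameterization of the Grassmannian average

### 4.1 The normalizing factor

Almost every $F$ is the column space of $C_A=\binom{I_k}{-A^\top}$ for a unique $A\in M_{k,n-k}$. Put $J=C_A^\top C_A=I+AA^\top$. We may take $\Gamma=C_AJ^{-1/2}$. In these coordinates the invariant measure is the matrix Cauchy law
$$dF=c_{n,k}(\det J)^{-n/2}\,dA,$$
where $c_{n,k}$ is a normalizing constant (Chikuse, 2003). The factor $J^{-1/2}$ and the density both couple all the entries of $A$, which prevents us from integrating them separately.

### 4.2 Reparameterization and the planar inequality

**Reparameterization.** We absorb $J^{1/2}$ into the projected variable. Kim, Lee and Park (2026) remove the same factor from envelope likelihoods in this way. Split $Z$ into its first $k$ rows $X$ and its remaining rows $Y$, and put
$$T_Af(X)=\int f(X+AY,Y)\,dY.$$
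This is the density of the image of $f$ under $C_A^\top=J^{1/2}\Gamma^\top$. Hence
$$T_Af(X)=(\det J)^{-m/2}R_Ff(J^{-1/2}X),\qquad [T_Af]_{\beta,n}=(\det J)^{mn/2}[R_Ff]_{\beta,n}.$$
At the exponent $-1/m$, this determinant cancels the density:
$$\int_{G_{n,k}}[R_Ff]_{\beta,n}^{-1/m}\,dF=c_{n,k}\int[T_Af]_{\beta,n}^{-1/m}\,dA.\tag{6}$$
In the same way,
$$\int_{G_{n,k}}|P_FK|^{-n/m}\,dF=c_{n,k}\int\big|\{X-AY:(X,Y)\in K\}\big|^{-n/m}\,dA.\tag{7}$$
The entries of $A$ now act by commuting shears.

**Integration of one entry.** For a function $\varphi\ge0$ of several variables and a weight $\alpha>0$, define the operations
$$N_x^\alpha\varphi=\Big(\int\varphi^{1/\alpha}\,dx\Big)^{\alpha},\qquad \mathcal M_a\varphi=\Big(\int\varphi^{-1}\,da\Big)^{-1}.$$
They are monotone in $\varphi$, and we compose them from right to left.

**Proposition 1.** *Let $\beta>0$ and $\alpha\ge\beta+2$. There is $c(\alpha,\beta)\in(0,\infty)$ such that every Borel function $\varphi:\mathbb R^2\to[0,\infty]$ satisfies*
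$$\mathcal M_aN_x^\alpha N_y^\beta\,\varphi(x+ay,y)\ \ge\ c(\alpha,\beta)\,N_y^{\beta+1}N_x^{\alpha-1}\varphi(x,y).\tag{8}$$
*Equality holds for $\varphi(v)=(r-q(v-v_0))_+^{\beta(\alpha-1)/2}$, where $r>0$, $v_0\in\mathbb R^2$ and $q$ is any positive definite quadratic form.*

Thus integrating one shear exchanges two adjacent norms and moves one unit of weight between them. The proof is in Section S1.

## 5 Sharp inequalities on matrix spaces

**Functions.** The first theorem is a sharp reverse inequality for the matrix Radon transform.

**Theorem 2.** *For every $\beta>0$ and every Borel function $f\ge0$ on $M_{n,m}$,*
$$\Big(\int_{G_{n,k}}[R_Ff]_{\beta,n}^{-1/m}\,dF\Big)^{-m}\ge\Lambda_m(\beta)\,[f]_{\beta,k}.\tag{9}$$
*Equality holds for $f=f_*$.*

As $\beta$ varies, the exponent $\beta/(\beta+k)$ on the right covers all of $(0,1)$. The proof is in Section S2.

**Sets.** The limit $\beta\downarrow0$ gives the isoperimetric inequality.

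**Theorem 3.** *Every Borel set $K\subset M_{n,m}$ satisfies*
$$\left(\int_{G_{n,k}}\Big(\frac{|P_FK|}{|\mathcal B_{k,m}|}\Big)^{-n/m}dF\right)^{-m/n}\ge\Big(\frac{|K|}{|\mathcal B_{n,m}|}\Big)^{k/n}.\tag{10}$$
*A convex body gives equality if and only if it has the form $Z_0+L_1\mathcal B_{n,m}L_2$ with $L_1\in GL_n$ and $L_2\in GL_m$.*

The proof is in Section S3. By Jensen's inequality, (10) also holds for every mean of order greater than $-n/m$, including the geometric and arithmetic means.

The order $-n/m$ cannot be lowered. If $L$ is invertible and not a multiple of an orthogonal matrix, then $L\mathcal B_{n,m}$ gives equality in (10) and has nonconstant shadow volume. Every mean of lower order is therefore strictly smaller.

## 6 Applications

### 6.1 Free transport

Take $n=2$, $k=1$ and $m=d$, and regard the two rows as position and velocity. Here $c_{2,1}=1/\pi$. By (6) and Theorem 2, the spatial density $\rho_t(x)=\int f(x-tv,v)\,dv$ satisfies the sharp bound
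$$\int_{\mathbb R}\|\rho_t\|_{\beta/(\beta+2)}^{-\beta/d}\,dt\le\pi\,\Lambda_d(\beta)^{-1/d}\,\|f\|_{\beta/(\beta+1)}^{-\beta/d}.$$
This is a reverse counterpart of the kinetic Strichartz estimates of Castella and Perthame (1996). For a Borel set $K\subset\mathbb R^{2d}$ of initial states, (7) and Theorem 3 give
$$\int_{\mathbb R}\big|\{x+tv:(x,v)\in K\}\big|^{-2/d}\,dt\le\pi\,\omega_d^{-2/d}\Big(\frac{|\mathcal B_{2,d}|}{|K|}\Big)^{1/d}.$$
Equality holds for the set of all trajectories that stay inside the hyperboloid $|x|^2\le1+t^2$.

### 6.2 Two-sided projections

For $K\subset M_{i,j}$, write $\operatorname{v}(K)=|K|/|\mathcal B_{i,j}|$. For $E\in G_{m,l}$, let $P_FKP_E\subset M_{k,l}$ be obtained by also projecting the rows onto $E$.

**Corollary 4.** *Let $1\le l<m$ and $s=\min\{n/l,\,m/k\}$. Every compact set $K\subset M_{n,m}$ satisfies*
$$\Big(\iint\operatorname{v}(P_FKP_E)^{-s}\,dE\,dF\Big)^{-1/s}\ge\operatorname{v}(K)^{kl/(nm)},$$
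*with equality for $\mathcal B_{n,m}$.*

*Proof.* Since $s\le m/k$, Theorem 3 for the transpose of $P_FK$, with Jensen's inequality, bounds the inner integral by $\operatorname{v}(P_FK)^{-sl/m}$. Since $sl/m\le n/m$, the same argument for $K$ bounds the outer integral. ∎

For $k=l=1$ and an origin-symmetric convex body, the integrand is a power of the support function of $K$ at a rank-one matrix of norm one. The cone-volume measure of $\mathcal B_{n,m}$ is uniform on these matrices. Corollary 4 is therefore the even $L_p$ Minkowski inequality with reference body $\mathcal B_{n,m}$, for all $p\ge-\min\{n,m\}$.

## 7 Concluding remarks and discussion

We found the sharp lower bound for simultaneous projections of real matrices in every dimension and rank. The role that ellipsoids play for one column passes to the operator norm ball. Formula (3) explains why this body appears. Given some of its columns, the remaining ones again fill a linear image of an operator norm ball, and the projection of that image depends only on the projections of the given columns. The proof of the equality case shows that a convex minimizer must have both properties.

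We classified the equality cases only among convex bodies. For general Borel sets and for functions, we have sharp constants and explicit extremizers, but no uniqueness theorem. The planar argument also uses the order of the real line, so it does not cover complex or quaternionic matrices.

# Supplementary Material

Sections S1, S2 and S3 prove Proposition 1, Theorem 2 and Theorem 3, respectively.

**Notation.** We write $\langle b\rangle=\sqrt{1+b^2}$ and $\kappa_r=\int_{\mathbb R}(1+t^2)^{-(r+1)/2}dt$. The relation $f\asymp g$ means that $f/g$ lies between two positive constants. Integration by parts gives
$$\int_{\mathbb R}t^2(1+t^2)^{-(r+3)/2}\,dt=\kappa_{r+2}/r,\qquad r>0.\tag{S1}$$

## S1 Proof of Proposition 1

Put $\ell=\alpha-\beta-1\ge1$. We build a map of the plane from one-dimensional monotone transports, as Barthe (1998) does for the Brascamp–Lieb inequalities. Here the slope variable is transported as well. The following lemma controls the resulting Jacobian. Its Hölder step is the moment–entropy argument of Lutwak, Yang and Zhang (2005).

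**Lemma 5.** *Let $w$ be continuous with $w(b)\asymp\langle b\rangle^{-\ell-3}$, and let $a\in C^1(\mathbb R)$ satisfy $a'\asymp1$. Put*
$$S=\int w,\qquad\Delta=\frac12\iint w(b_1)w(b_2)\,(a(b_1)-a(b_2))(b_1-b_2)\,db_1\,db_2.$$
*Then, with $C_1=\ell(1+1/\ell)^{\ell+1}\kappa_\ell^2$,*
$$\Big(\int(w^{\ell+1}a')^{1/(\ell+3)}\,db\Big)^{\ell+3}\le C_1S^{\ell-1}\Delta.$$
*Equality holds if $a(b)=b$ and $w=P^{-(\ell+3)/2}$, where $P$ is a positive polynomial of degree two.*

*Proof.* Let $g(b)=\int_0^b\sqrt{a'}$, and let $\bar g$ and $\sigma^2$ be its mean and variance under the density $w/S$. By Cauchy–Schwarz,
$$(g(b_1)-g(b_2))^2\le(a(b_1)-a(b_2))(b_1-b_2).$$
Hence $S^2\sigma^2\le\Delta$.

Put $t=(g-\bar g)/(\sigma\sqrt\ell)$. Then $a'=\ell\sigma^2t'^2$ and $\int w(1+t^2)=S(1+1/\ell)$. Hölder's inequality gives
$$\Big(\int(w^{\ell+1}t'^2)^{1/(\ell+3)}\Big)^{\ell+3}\le\Big(\int w(1+t^2)\Big)^{\ell+1}\Big(\int\frac{t'\,db}{(1+t^2)^{(\ell+1)/2}}\Big)^2.$$
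The last integral equals $\kappa_\ell$, and the inequality follows.

In the stated special case, $g(b)=b$, and (S1) shows that $P$ is proportional to $1+t^2$. Both steps are then equalities. ∎

*Proof of Proposition 1.* Write $f=\varphi^{1/\beta}$, and set
$$Xf(a,x)=\int f(x+ay,y)\,dy,\qquad N(a)=\Big(\int Xf(a,x)^{\beta/\alpha}dx\Big)^{\alpha},\qquad I=\int\frac{da}{N(a)}.$$
The left side of (8) is $1/I$.

**Step 1: Reduction to regular functions.** Call $f$ *regular* if it is a nonnegative continuous function of compact support plus $\varepsilon e^{-x^2-y^2}$, for some $\varepsilon>0$. It suffices to prove (8) for regular $f$.

Indeed, by inner regularity and monotone convergence, we may first assume that $f$ is a finite nonnegative combination of indicators of compact sets. Such a function is a decreasing limit of regular functions $f_j$. Then $N_j(a)\downarrow N(a)$ by dominated convergence, so $I_j\uparrow I$. The right side of (8) is at least as large for $f_j$ as for $f$.

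For regular $f$, we have $Xf(a,x)=\langle a\rangle^{-1}\hat f(\arctan a,\,x/\langle a\rangle)$, where $\hat f$ is the Radon transform with respect to arc length. It is continuous and positive on $[-\pi/2,\pi/2]\times\mathbb R$, with uniform Gaussian tails. In particular, $N(a)\asymp\langle a\rangle^{\ell+1}$.

**Step 2: Duality.** Define probability densities
$$\nu(a)=\frac1{I\,N(a)},\qquad\rho_a(x)=\frac{Xf(a,x)^{\beta/\alpha}}{N(a)^{1/\alpha}},$$
and put
$$V(x,y)=\int\nu(a)^{(\beta+1)/\beta}\rho_a(x-ay)^{-(\ell+1)/\beta}\,da,\qquad\mathcal E(V)=\int\Big(\int V^{-\beta/\ell}dx\Big)^{\ell}dy.$$
Tonelli's theorem gives $\iint fV=\int\nu^{(\beta+1)/\beta}N^{1/\beta}\,da=I^{-1/\beta}$. Hölder's inequality in $x$ gives
$$N_x^{\beta+\ell}\varphi\le\Big(\int fV\,dx\Big)^\beta\Big(\int V^{-\beta/\ell}dx\Big)^\ell.$$
Hölder's inequality in $y$ then gives
$$N_y^{\beta+1}N_x^{\alpha-1}\varphi\le\mathcal E(V)/I.\tag{S2}$$
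It remains to bound $\mathcal E(V)$ sharply.

**Step 3: The model function.** Consider $f_0=(1-x^2-y^2)_+^{(\beta+\ell)/2}$. Put $Q(b,z)=1+b^2-z^2$. The densities of Step 2 for $f_0$ are
$$\nu_0(b)\propto\langle b\rangle^{-\ell-1},\qquad\rho_{0,b}(z)\propto\langle b\rangle^{-\beta-1}Q(b,z)_+^{\beta/2},$$
with constants independent of $b$. For $|z|<\langle b\rangle$, it follows that
$$\nu_0(b)^{(\beta+1)/\beta}\rho_{0,b}(z)^{-(\ell+1)/\beta}=c_0\,u(b,z),\qquad u:=Q^{-(\ell+1)/2},$$
for a constant $c_0>0$.

On the open unit disc $\mathbb D$, put $s=x/\sqrt{1-y^2}$. Completing the square in $b$ gives
$$\int Q(b,x-by)^{-(r+1)/2}\,db=\kappa_r(1-y^2)^{-1/2}(1-s^2)^{-r/2}.\tag{S3}$$
Let $W$ denote this function for $r=\ell$. The function $V$ of Step 2 for $f_0$ is then $V_0=c_0W$ on $\mathbb D$, and we set $V_0=\infty$ elsewhere.

For fixed $y$, both $f_0V_0$ and $V_0^{-\beta/\ell}$ are proportional to $(1-s^2)^{\beta/2}$. Moreover, both $\int f_0V_0\,dx$ and $(\int V_0^{-\beta/\ell}dx)^\ell$ are proportional to $(1-y^2)^{(\beta+\ell)/2}$. So (S2) is an equality for $f_0$, and $0<\mathcal E(V_0)<\infty$. We will prove that
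$$\mathcal E(V)\le\mathcal E(V_0)\quad\text{for every regular }f.\tag{S4}$$

Let $\tau(b,z)=\int_0^zQ(b,t)^{-(\ell+3)/2}dt$ and $\eta(b)=(1,-b)^\top$. For $v=(x,y)\in\mathbb D$, define
$$\Theta_0(v)=\int\tau(b,\eta(b)\cdot v)\,\eta(b)\,db.$$
Explicitly,
$$\Theta_0(v)=\kappa_{\ell+2}\left(\int_0^s\frac{dt}{(1-t^2)^{(\ell+2)/2}},\ \ \frac{y\,(1-s^2)^{-\ell/2}}{\ell\sqrt{1-y^2}}\right).\tag{S5}$$
The first coordinate follows from (S3) with $r=\ell+2$, since that coordinate vanishes at $x=0$ by oddness in $b$. The second follows from the symmetry of $D\Theta_0$, from $\Theta_0(0)=0$, and from its $y$-derivative at $x=0$. By (S1), that derivative is $\kappa_{\ell+2}\,\ell^{-1}(1-y^2)^{-3/2}$.

Formula (S5) shows that $\Theta_0$ is a diffeomorphism from $\mathbb D$ onto $\mathbb R^2$, and that its first coordinate depends only on $s$.

**Step 4: The transport map.** Let $f$ be regular. Define increasing $C^1$ bijections $a:\mathbb R\to\mathbb R$ and $z_b:\mathbb R\to(-\langle b\rangle,\langle b\rangle)$ by
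$$\nu(a(b))\,a'(b)=\nu_0(b),\qquad\rho_{0,b}(z_b(t))\,z_b'(t)=\rho_{a(b)}(t).$$
Since $\nu\asymp\nu_0$, comparison of tails gives $\langle a(b)\rangle\asymp\langle b\rangle$. Hence $a'\asymp1$.

From now on, $z_b$ and $z_b'$ are evaluated at $x-a(b)y$. Let $v=(x,y)$ range over a compact set. Then $|x-ay|/\langle a\rangle$ is bounded. By Step 1, the distribution function of $\rho_a$ at $x-ay$ stays away from $0$ and $1$. Thus $|z_b|/\langle b\rangle$ stays away from $1$, and $z_b'\asymp1$, uniformly in $b$. Consequently,
$$w(b):=Q(b,z_b)^{-(\ell+3)/2}z_b'\asymp\langle b\rangle^{-\ell-3},\qquad\tau(b,z_b)=O(\langle b\rangle^{-\ell-2}).$$
By dominated convergence, the map
$$\Theta(v)=(\Theta_1(v),\Theta_2(v))=\int\tau(b,z_b)\,\eta(b)\,db$$
is $C^1$ on $\mathbb R^2$, and
$$D\Theta=\int w(b)\begin{pmatrix}1&-a(b)\\-b&b\,a(b)\end{pmatrix}db.$$
In the notation of Lemma 5, $\partial_x\Theta_1=S>0$ and $\det D\Theta=\Delta>0$.

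The average of $D\Theta$ along a segment has the same form, with another positive weight in place of $w$. It is therefore invertible, and $\Theta$ is injective.

**Step 5: A pointwise bound.** Put $p(b)=(z_b')^{\ell+1}a'(b)$. The two transport equations give
$$V(v)=c_0\int u(b,z_b)\,p^{-1/\beta}\,db.$$
Also, $(w^{\ell+1}a')^{1/(\ell+3)}=u(b,z_b)\,p^{1/(\ell+3)}$. By Hölder's inequality and Lemma 5,
$$\Big(\int u(b,z_b)\,db\Big)^{\beta+\ell+3}\le\Big(\int u\,p^{-1/\beta}\Big)^{\beta}\Big(\int u\,p^{1/(\ell+3)}\Big)^{\ell+3}\le C_1\,(V/c_0)^\beta S^{\ell-1}\Delta.\tag{S6}$$

To bound the left side from below, note that $\partial_zu=(\ell+1)\,z\,\partial_z\tau$. For any $z,z^*\in(-\langle b\rangle,\langle b\rangle)$, this gives
$$u(b,z)-u(b,z^*)-(\ell+1)z^*\big(\tau(b,z)-\tau(b,z^*)\big)=(\ell+1)\int_{z^*}^z(t-z^*)\,\partial_t\tau(b,t)\,dt\ge0.$$
Take $v^*=\Theta_0^{-1}(\Theta(v))$, $z^*=\eta(b)\cdot v^*$ and $z=z_b$, and integrate in $b$. The terms containing $\tau$ give a multiple of $v^*\cdot(\Theta(v)-\Theta_0(v^*))$, which is zero. Hence $\int u(b,z_b)\,db\ge W(v^*)$.

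Define $\Psi=C_1c_0^{-\beta}\,(W\circ\Theta_0^{-1})^{-(\beta+\ell+3)}$ on $\mathbb R^2$. Then (S6) yields
$$V^{-\beta}\le\Psi(\Theta)\,(\partial_x\Theta_1)^{\ell-1}\det D\Theta.\tag{S7}$$

**Step 6: Integration.** Consider the probability measure proportional to $(1-s^2)^{\beta/2}ds$ on $(-1,1)$. Let $\mu$ be the density of its image under the first coordinate in (S5). Then $\mu$ is continuous and positive on $\mathbb R$.

For each $y$, the function $\omega=\mu(\Theta_1)\,\partial_x\Theta_1$ satisfies $\int\omega\,dx\le1$. Since $\ell\ge1$, Hölder's inequality gives
$$\Big(\int V^{-\beta/\ell}dx\Big)^\ell\le\int V^{-\beta}\omega^{1-\ell}\,dx.\tag{S8}$$
By (S7), (S8) and the injectivity of $\Theta$,
$$\mathcal E(V)\le\int_{\mathbb R^2}\Psi(\zeta)\,\mu(\zeta_1)^{1-\ell}\,d\zeta.\tag{S9}$$

To evaluate the right side, repeat the computation on $\mathbb D$ for the model function, where $a(b)=b$, $z_b(t)=t$ and $\Theta=\Theta_0$.

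- Lemma 5 is an equality, because $Q(b,x-by)$ is a positive quadratic in $b$.
- The remaining steps of (S7) are equalities, because $p=1$ and $v^*=v$.
- Inequality (S8) is an equality, because $\omega$ is a probability density in $x$ proportional to $V_0^{-\beta/\ell}$.
- The change of variables is an equality, because $\Theta_0$ is onto.

So the right side of (S9) equals $\mathcal E(V_0)$. This proves (S4). By (S2), inequality (8) holds with $c(\alpha,\beta)=1/\mathcal E(V_0)$, and $f_0^\beta$ gives equality.

Finally, both sides of (8) are homogeneous of degree one in $\varphi$. They are invariant under translations and under the shears $(x,y)\mapsto(x+ty,y)$. Replacing $\varphi$ by $\varphi(x/\lambda_1,y/\lambda_2)$ multiplies both by $\lambda_1^{\alpha-1}\lambda_2^{\beta+1}$. These operations take $f_0^\beta$ to every function in the equality statement. ∎

## S2 Proof of Theorem 2

### S2.1 One column

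Let $m=1$, $d=n-k$, $\varphi=f^\beta$ and $\varphi_A(x,y)=\varphi(x+Ay,y)$. By (6), the left side of (9) is a constant multiple of
$$\mathcal M_A\,N_{x_k}^{\beta+n}\cdots N_{x_1}^{\beta+n}\,N_{y_1}^{\beta}\cdots N_{y_d}^{\beta}\,\varphi_A.\tag{S10}$$
By Tonelli's theorem, $\mathcal M_A$ is the composition of the operations $\mathcal M_{a_{ij}}$ in any order. We eliminate the entries one at a time, in the manner of the rank-one factorization of Gindikin and Karpelevich (1962). We take $j=1,\dots,d$ and, for each $j$, we take $i=1,\dots,k$.

Just before step $(i,j)$, the eliminated entries have been set to zero. The norms, from outermost to innermost, are arranged as follows.

| Variables | $y_1,\dots,y_{j-1}$ | $x_k,\dots,x_i$ | $y_j$ | $x_{i-1},\dots,x_1$ | $y_{j+1},\dots,y_d$ |
|---|---|---|---|---|---|
| Weight | $\beta+k$ | $\beta+n-j+1$ | $\beta+i-1$ | $\beta+n-j$ | $\beta$ |

The variables $x_i$ and $y_j$ are adjacent. Their weights $\alpha'=\beta+n-j+1$ and $\beta'=\beta+i-1$ satisfy $\alpha'-\beta'=n+2-i-j\ge2$.

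Fix the other remaining entries, and let $A'$ be $A$ with $a_{ij}$ set to zero. Let $\psi$ be the result of applying to $\varphi_{A'}$ all the norms to the right of $y_j$. The shears commute, and these norms involve neither $x_i$ nor $y_j$. Applying the same norms to $\varphi_A$ therefore gives $\psi(x_i+a_{ij}y_j,\,y_j)$, with the outer variables as parameters.

Inequality (2) with $r=-\gamma$ says that $\mathcal M_aN_w^\gamma\ge N_w^\gamma\mathcal M_a$. We use it to move $\mathcal M_{a_{ij}}$ inside the outer norms, and then apply Proposition 1 to $\psi$. This gives a lower bound equal to $c(\alpha',\beta')$ times the expression for the next step.

After the last step, every weight equals $\beta+k$, so the expression is $[f]_{\beta,k}$. This proves (9) for $m=1$ with some positive constant.

We now check that every step is an equality for $f_*$. Here $\varphi_{A'}=(1-q)_+^{\beta(\beta+k)/2}$ for a positive definite quadratic form $q$. Applying a norm of weight $\gamma$ to such a function gives a multiple of a function of the same type, with the exponent increased by $\gamma/2$. Twice the exponent of $\psi$ is therefore
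$$\beta(\beta+k)+(i-1)(\beta+n-j)+(d-j)\beta=\beta'(\alpha'-1).$$
This is the extremal exponent in Proposition 1.

Let $w$ denote the outer variables. Completing the square shows that $\psi$ is a constant times a power of
$$\big(1-q_1(w)-q_2((x_i,y_j)-Lw)\big)_+,$$
with $q_1,q_2$ positive definite and $L$ linear. So Proposition 1 is an equality for each $w$. By translation and scaling, $N_{x_i}^{\alpha'}N_{y_j}^{\beta'}\psi(x_i+a_{ij}y_j,y_j)$ is a function of $w$ times a function of $a_{ij}$. Hence each use of (2) is also an equality. By (5), the constant obtained is $\Lambda_1(\beta)$.

### S2.2 Adding a column

Let $m\ge2$, and assume (9) for $m-1$ columns. By monotone convergence, we may assume that $f$ is bounded, compactly supported and not almost everywhere zero. Write $f_z=f(z,\cdot)$, where $z$ is the first column. Put
$$\Lambda=\Lambda_{m-1}(\beta),\qquad\beta_1=\beta+m-1,\qquad H(z)=\int f_z^{\beta/(\beta+k)},\qquad g_F(z)=[R_Ff_z]_{\beta,n}.$$
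Where $H>0$, define
$$u_F=\big(\Lambda H^{\beta+k}/g_F\big)^{1/(m-1)},$$
and let $u_F=0$ elsewhere. The induction hypothesis says that $\int u_F(z)\,dF\le1$ for every $z$.

The function $h=H^{(\beta_1+k)/\beta_1}$ on $\mathbb R^n$ does not depend on $F$. It satisfies $\Lambda h^{\beta_1}=g_F\,(u_FH)^{m-1}$. Hölder's inequality on each translate of $F^\perp$ gives
$$\Lambda\,(R_Fh)^{\beta_1}\le\big(R_F(g_F^{1/\beta})\big)^{\beta}\big(R_F(u_FH)\big)^{m-1}.$$
Raise this to the power $1/(\beta_1+n)$, integrate over $\mathbb R^k$, and apply Hölder's inequality again:
$$\Lambda\,[R_Fh]_{\beta_1,n}\le\big[R_F(g_F^{1/\beta})\big]_{\beta,n}\Big(\int u_FH\Big)^{m-1}.$$

Next, $R_Ff(x,\cdot)=\int R_Ff_{\Gamma x+\Gamma_0y}\,dy$. Inequality (2) with $r=\beta/(\beta+n)$ gives
$$\|R_Ff(x,\cdot)\|_r\ge R_F(g_F^{1/\beta})(x).$$
Combining the last two displays,
$$\Lambda\,[R_Fh]_{\beta_1,n}\le[R_Ff]_{\beta,n}\Big(\int u_FH\Big)^{m-1}.\tag{S11}$$

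Now apply Hölder's inequality on $G_{n,k}$, and then Section S2.1 to $h$ with parameter $\beta_1$:
$$\begin{aligned}\Big(\int[R_Ff]_{\beta,n}^{-1/m}dF\Big)^m&\le\frac1\Lambda\Big(\int[R_Fh]_{\beta_1,n}^{-1}\,dF\Big)\Big(\iint u_FH\,dz\,dF\Big)^{m-1}\\&\le\frac{(\int H)^{-(\beta_1+k)}\,(\int H)^{m-1}}{\Lambda\,\Lambda_1(\beta_1)}.\end{aligned}\tag{S12}$$
By (4), the last expression is $(\Lambda_m(\beta)[f]_{\beta,k})^{-1}$. This proves (9), and (5) gives equality for $f_*$. ∎

## S3 Proof of Theorem 3

### S3.1 The inequality and its invariance

Let $K$ be compact with $|K|>0$. There is $C<\infty$ such that $R_F\mathbf 1_K\le C\,\mathbf 1_{P_FK}$ for all $F$. Theorem 2 gives
$$\int|P_FK|^{-(\beta+n)/m}\,dF\le C^{\beta/m}\big(\Lambda_m(\beta)\,|K|^{\beta+k}\big)^{-1/m}.$$
Let $\beta\downarrow0$ and use Fatou's lemma. Since $\Lambda_m(0)=|\mathcal B_{k,m}|^n/|\mathcal B_{n,m}|^k$, we obtain (10). Inner regularity extends it to Borel sets.

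Equality holds for $\mathcal B_{n,m}$, because each of its shadows is $\mathcal B_{k,m}$. The ratio of the two sides is unchanged by translations, by right multiplication by $GL_m$, and by left multiplication by orthogonal matrices.

If $L$ is a positive diagonal matrix, rescaling the entries of $A$ shows that replacing $K$ by $LK$ multiplies (7) by $(\det L)^{-k}$. It multiplies $|K|^{-k/m}$ by the same factor. The singular value decomposition now gives invariance under $GL_n$. So all the bodies listed in the theorem give equality.

### S3.2 The equality case

We use induction on $m$. The case $m=1$ is the equality statement in (1). Let $m\ge2$, and let $K$ be a convex body that gives equality.

**Step 1: Choice of the first column.** For each $\xi\ne0$, the convex body $\xi^\top K\subset\mathbb R^m$ has a unique support point in almost every direction. By Fubini's theorem, some direction has this property for almost every $\xi$. Multiply $K$ on the right by an orthogonal matrix so that this direction is the first coordinate. Then, for almost every $\xi$, the first coordinate has a unique maximizer and a unique minimizer on $\xi^\top K$.

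Let $\Omega\subset\mathbb R^n$ be the interior of the set of first columns of elements of $K$. For $z\in\Omega$, the section $K_z=\{Z':(z,Z')\in K\}$ is a convex body, and it depends continuously on $z$.

**Step 2: Conditions on the sections.** We repeat Section S2.2 for sets. Put $\Lambda=\Lambda_{m-1}(0)$ and, on $\Omega$,
$$H(z)=|K_z|,\qquad u_F(z)=\Big(\frac{\Lambda H(z)^k}{|P_FK_z|^n}\Big)^{1/(m-1)},\qquad h=H^{(k+m-1)/(m-1)}.$$
Extend these functions by zero. By (10) for $m-1$ columns, $\int u_F(z)\,dF\le1$.

The set $P_FK_z$ is contained in the section $(P_FK)_x$ with $x=\Gamma^\top z$. Hence
$$\Lambda\,R_Fh(x)^{m-1}\le|(P_FK)_x|^n\,R_F(u_FH)(x)^{m-1}.\tag{S13}$$
Raising this to the power $1/(n+m-1)$ and applying Hölder's inequality in $x$ gives
$$\Lambda\,[R_Fh]_{m-1,n}\le|P_FK|^n\Big(\int u_FH\Big)^{m-1}.$$
This is (S11) with $\beta=0$ and with $|P_FK|^n$ in place of $[R_Ff]_{\beta,n}$. The computation (S12), with $\beta_1=m-1>0$, now proves (10) again.

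Since $K$ gives equality, $\int u_F(z)\,dF=1$ for almost every $z\in\Omega$. Also, (S13) is an equality for almost every $(F,x)$. As $u_FH>0$ on $\Omega$, this forces $|P_FK_z|=|(P_FK)_{\Gamma^\top z}|$ for almost every $(F,z)$. By continuity, both conclusions hold for all $F$ and all $z\in\Omega$. Nested convex bodies of equal volume coincide, so we have two properties.

- **(a)** Every section $K_z$ gives equality in (10) for $m-1$ columns.
- **(b)** The shadow $P_FK_z$ depends on $z$ only through $\Gamma^\top z$.

Suppose $\xi\ne0$ and $\xi\cdot(z-z')=0$. Since $k<n$, some $F$ contains $\xi$ and is orthogonal to $z-z'$. Property (b) then gives
$$\xi^\top K_z=\xi^\top K_{z'}.\tag{S14}$$
This common set is the section of $\xi^\top K$ at first coordinate $t=\xi\cdot z$. Indeed, among the points of $K$ whose first column has inner product $t$ with $\xi$, those with first column in $\Omega$ are dense.

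**Step 3: The form of the sections.** By (a) and the induction hypothesis,
$$K_z=C_z+Q_z^{1/2}\,\mathcal B_{n,m-1}B_z,$$
where $Q_z$ and $B_z$ are positive definite and $\det B_z=1$. Thus $\xi^\top K_z$ is the ellipsoid with center $\xi^\top C_z$, shape $B_z$ and scale $(\xi^\top Q_z\xi)^{1/2}$. These ellipsoids determine $C_z$, $Q_z$ and $B_z$, which are therefore continuous in $z$.

Since $n\ge2$, any two points $z,z'$ satisfy (S14) for some $\xi\ne0$. Hence $B_z=B$ is constant. Also by (S14), both $\xi^\top C_z$ and $q(z,\xi)=\xi^\top Q_z\xi$ depend on $z$ only through $\xi\cdot z$. In the sense of distributions in $z$, this means that
$$\xi_j\,\partial_iq=\xi_i\,\partial_jq\qquad\text{for all }i,j.$$

These are polynomial identities in $\xi$. They imply $\partial_iq=\xi_ip$ for a single $p$ that is linear in $\xi$. By symmetry of second derivatives, $p$ satisfies the same identities. So $\partial_ip=\xi_ir$ with $r$ independent of $\xi$, and one more application shows that $r$ is constant. The same argument applies to each entry of $\xi^\top C_z$. Therefore
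$$Q_z=Q_0+zb^\top+bz^\top+c\,zz^\top,\qquad C_z=C_0+z\gamma^\top,$$
for constant matrices $Q_0,C_0$, vectors $b,\gamma$ and a scalar $c$.

**Step 4: The domain.** By Step 1, for almost every $\xi$ the diameter of the section of $\xi^\top K$ at $t$ tends to zero as $t$ tends to either end of the interval $\xi\cdot\Omega$. Hence the polynomial
$$t\mapsto\xi^\top Q_0\xi+2(b\cdot\xi)\,t+c\,t^2$$
is positive inside this interval and vanishes at both ends. It follows that $c<0$. Completing the square gives
$$Q_z=|c|\,\big(\Sigma-(z-z_0)(z-z_0)^\top\big)$$
for some $z_0$ and some positive definite $\Sigma$.

The ends of $\xi\cdot\Omega$ are then $\xi\cdot z_0\pm(\xi^\top\Sigma\xi)^{1/2}$ for almost every $\xi$, and so for every $\xi$ by continuity. Thus $\Omega=\{z_0+\Sigma^{1/2}w:|w|<1\}$.

For $z=z_0+\Sigma^{1/2}w$, orthogonal invariance of the ball gives
$$Q_z^{1/2}\mathcal B_{n,m-1}=|c|^{1/2}\,\Sigma^{1/2}(I-ww^\top)^{1/2}\mathcal B_{n,m-1}.$$
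Comparing with (3) and taking closures, we obtain
$$K=(z_0,\ C_0+z_0\gamma^\top)+\Sigma^{1/2}\,\mathcal B_{n,m}\begin{pmatrix}1&\gamma^\top\\0&|c|^{1/2}B\end{pmatrix}.$$
This is the required form. ∎
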